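\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}

\begin{document}
\title{\bf Homogenization of monostable and bistable reaction-diffusion equations in a random habitat}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $u_t=\Delta u+f(x,u,\omega)$ in $\R^d$ when $f$ is a stationary random field with a finite range of dependence. We prove that, almost surely and on large scales, the invaded region moves with a deterministic normal velocity depending only on the normal direction. This holds for monostable reactions without any KPP condition: for all of them if $d\le3$, and in every dimension if the state $0$ is linearly unstable. It also holds in every dimension for bistable reactions whose intermediate steady states are all unstable. In several dimensions, results of this generality were known for KPP reactions, and for ignition reactions with $d\le3$. The main step is to show that a solution can be stopped and restarted without its leading edge, at a negligible cost.
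\end{abstract}

\section{Introduction and main results}

We consider solutions, with values in $[0,1]$, of
\begin{equation}\label{eq}
u_t=\Delta u+f(x,u,\omega),\qquad t>0,\ x\in\R^d,
\end{equation}
where $\omega$ ranges over a probability space $(\Omega,\mathcal F,\PP)$. The question is whether the region invaded by the state $1$ obeys a deterministic law of motion on large scales.

The following assumptions are always in force. The function $f$ is measurable and of class $C^1$ in $u$, and there are $M\ge1$ and $\alpha,\delta_0\in(0,1)$ such that, for every $\omega$,
\begin{equation}\label{H1}
\|\partial_uf\|_{C^{0,\alpha}(\R^d\times[0,1])}\le M,\quad f(\cdot,0)=f(\cdot,1)=0,\quad \partial_uf\le0\ \hbox{ for }u\ge1-\delta_0 .
\end{equation}
The coefficient $\partial_uf(x,0,\omega)$ is either nonnegative for all $(x,\omega)$ or nonpositive for all $(x,\omega)$. To make $1$ the invading state, we assume that $f(x,u,\omega)\ge f_0(u)$, where $f_0\in C^1([0,1])$ vanishes at $0$ and $1$ and satisfies, for some $\theta\in(0,1)$,
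\begin{equation}\label{H2}
f_0\le0\hbox{ on }[0,\theta],\quad f_0>0\hbox{ on }(\theta,1),\quad f_0'(1)<0,\quad\int_0^1f_0>0 .
\end{equation}
Lastly, the law of $f$ is invariant under the translations of $\Z^d$, and $f$ has a finite range of dependence: for some $\rho>0$, its restrictions to $E\times[0,1]$ and $E'\times[0,1]$ are independent whenever $\dist(E,E')\ge\rho$. Periodic reactions are included.

We call $f$ \emph{monostable} if $f(x,u,\omega)\ge f_1(u)$ for some $f_1\in C^1([0,1])$ with $f_1>0$ on $(0,1)$ and $f_1'(1)<0$. In that case $\theta$ can be taken arbitrarily small. Two model examples are
\begin{equation}\label{examples}
f=u(1-u)\big(a(x,\omega)+b(x,\omega)u\big)\qquad\hbox{and}\qquad f=u(1-u)\big(u-\vartheta(x,\omega)\big).
\end{equation}
With $a\ge0$ and $\inf b>0$, the first one is monostable, and it violates the KPP condition $f\le\partial_uf(x,0,\omega)u$ wherever $b>a$. With $0<\inf\vartheta\le\sup\vartheta<1/2$, the second one is bistable.

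\subsubsection*{Homogenization}

The change of variables $u^\eps(t,x)=u(t/\eps,x/\eps)$ turns \eqref{eq} into
\begin{equation}\label{eqeps}
u^\eps_t=\eps\Delta u^\eps+\eps^{-1}f(x/\eps,u^\eps,\omega).
\end{equation}
Given a Lipschitz function $c^*:\mathbb S^{d-1}\to(0,\infty)$, set $H(p)=c^*(p/|p|)|p|$ and $H(0)=0$. For a nonempty open set $U\subset\R^d$, let $\mathcal T_U$ be the unique nonnegative Lipschitz viscosity solution of
\begin{equation}\label{eik}
H(\nabla\mathcal T_U)=1\ \hbox{ in }\R^d\setminus\overline U,\qquad \mathcal T_U=0\ \hbox{ on }\overline U .
\end{equation}
Thus $\mathcal T_U(x)$ is the time at which $x$ is reached when $U$ expands with normal velocity $c^*(e)$, where $e$ is the outer normal.

\begin{defi}\label{defhom}
Equation \eqref{eq} homogenizes if there are a deterministic Lipschitz function $c^*:\mathbb S^{d-1}\to(0,\infty)$ and an event of probability one on which the following holds. For every nonempty open set $U$, every $\theta'\in(\theta,1]$ and every family of solutions of \eqref{eqeps} with $\theta'\one_U\le u^\eps(0,\cdot)\le\one_U$, one has, locally uniformly as $\eps\to0$,
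$$u^\eps\to1\ \hbox{ in }\{t>\mathcal T_U(x)\},\qquad u^\eps\to0\ \hbox{ in }\{0\le t<\mathcal T_U(x)\}.$$
\end{defi}

\subsubsection*{Some known results}

In dimension one, deterministic spreading speeds in stationary ergodic media were obtained in \cite{gf} for KPP reactions and in \cite{nr,z2} for ignition and certain bistable reactions. In higher dimensions, homogenization for KPP reactions was stated by Lions and Souganidis \cite{ls}, and a proof was given by Zlato\v s \cite{z3}. In that case the motion is governed by the linearization at $0$.

Without the KPP condition, Lin and Zlato\v s \cite{lz} gave sufficient conditions for homogenization in terms of Wulff shapes and front speeds, and verified them for isotropic ignition reactions with $d\le3$. They left open the problem of homogenization for general non-KPP reactions which are i.i.d.\ in space \cite[Section~1.2]{lz}. Zhang and Zlato\v s \cite{zz,zz2} solved it for pure ignition reactions with $d\le3$, and obtained conditional results for ignition reactions with $d\ge4$. To our knowledge, the monostable and bistable cases have remained open for $d\ge2$. Even for periodic monostable reactions, the homogenization theorems of \cite{ag,lz} require $U$ to be convex. We refer to \cite{bs,ghr} for other results in periodic media.

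The obstacle in the monostable case is the leading edge of the solution. An ignition reaction does not amplify small values of $u$, so that the future motion is essentially determined by the present invaded region. A monostable reaction can amplify exponentially small values, which depend on the whole past and on the medium far ahead. At the same time, the speed need not be given by the linearized equation.

\subsubsection*{Monostable reactions}

\begin{theo}\label{thmono}
Let $f$ be monostable. Then \eqref{eq} homogenizes in each of the following cases:
\begin{itemize}
\item[(i)] $d\le3$;
\item[(ii)] $d$ is arbitrary and $\partial_uf(\cdot,0,\omega)\not\equiv0$ with positive probability;
\item[(iii)] $d\ge4$ and $\liminf_{u\to0^+}u^{-d/(d-2)}f_1(u)>0$.
\end{itemize}
\end{theo}

We do not need to know in which directions the fronts are pulled or pushed, and no convexity of $H$ or $U$ is required. The only monostable reactions left out are those in dimension $d\ge4$ with $\partial_uf(\cdot,0,\cdot)\equiv0$ which violate~(iii). We do not know whether they homogenize. The same question is open for ignition reactions with $d\ge4$.

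\subsubsection*{Bistable reactions}

For bistable reactions some further assumption is necessary, since homogenization can fail even for periodic ones in dimension one \cite{z2}. We use the condition through which Ding, Hamel and Zhao \cite{dhz}, relying on \cite{fz}, obtained pulsating fronts in periodic media: the instability of intermediate steady states. Let $\mathcal H$ be the closure, for locally uniform convergence, of the set of all translates $f(\cdot+y,\cdot,\omega)$. By \eqref{H1}, $\mathcal H$ is compact, and convergence in $\mathcal H$ implies that of the $u$-derivatives.

\begin{defi}\label{defunst}
An intermediate steady state is a classical solution $0<w<1$ of $\Delta w+h(x,w)=0$ in $\R^d$, with $h\in\mathcal H$. It is unstable if the largest Dirichlet eigenvalue of $\Delta+\partial_uh(x,w(x))$ in some ball is positive, and semistable otherwise.
\end{defi}

\begin{theo}\label{thbist}
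Let $d\ge1$. If all intermediate steady states are unstable, then \eqref{eq} homogenizes.
\end{theo}

The next result shows that this condition holds for weakly disordered and for slowly varying bistable media. It is a multidimensional counterpart of the large-period analysis in \cite[Section~2.4]{dhz}.

\begin{pro}\label{proslow}
Let $\mathcal K$ be a compact subset of $C^2([0,1])$. Assume that each $k\in\mathcal K$ has exactly three zeros $0<\vartheta_k<1$, with $k'(0)<0$, $k'(\vartheta_k)>0$, $k'(1)<0$ and $\int_0^1k>0$. Then there is $\kappa=\kappa(\mathcal K,d)>0$ with the following property. If $f(x,\cdot,\omega)\in\mathcal K$ for all $(x,\omega)$ and $|f(x,u,\omega)-f(y,u,\omega)|\le\kappa$ whenever $|x-y|\le1$, then all intermediate steady states are unstable.
\end{pro}

For instance, the cubic in \eqref{examples}, with $\vartheta(x/\Lambda,\omega)$ in place of $\vartheta(x,\omega)$, homogenizes for all large integers $\Lambda$ and in every dimension.

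\subsubsection*{A general criterion}

Both theorems follow from a criterion which does not refer to the type of the reaction. Let $B_r(x)$ denote the closed ball of center $x$ and radius $r$, and $B_r=B_r(0)$. By the classical construction of \cite{aw}, there are $\theta_1\in(\theta,1)$ and a Lipschitz function $0\le\psi\le\theta_1$, equal to $\theta_1$ on $B_{\sqrt d}$ and supported in some ball $B_{r_0}$, such that the solution of $u_t=\Delta u+f_0(u)$ starting from $\psi$ increases to $1$ locally uniformly. For a nonempty set $A\subset\R^d$, let $u_A$ be the solution of \eqref{eq} with initial datum $\psi_A=\sup_{z\in A}\psi(\cdot-z)$. We define the \emph{arrival time} and the \emph{transition time} by
\begin{align*}
T_A(x)&=\min\{t\ge0:\ u_A(t,\cdot)\ge\psi(\cdot-x)\},\\
S_\eta(R)&=\sup\big\{(T_A(x)-t)^+:\ A\ne\emptyset,\ t\ge0,\ |x|\le R,\ u_A(t,x)\ge\eta\big\}.
\end{align*}
When $A=\{z\}$ we write $u_z$ and $T_z$.

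\begin{theo}\label{thcrit}
Assume that, almost surely,
\begin{equation}\label{W}
S_\eta(R)=o(R^{1/4})\ \hbox{ as }R\to\infty,\ \hbox{ for every }\eta\in(0,1).
\end{equation}
Then \eqref{eq} homogenizes.
\end{theo}

Our starting point is an idea from \cite[Sections~2.3 and~3.2]{dhz}: a solution which increases in time cannot come to rest near an unstable steady state, because a truncated eigenfunction acts as a barrier. Here this idea bounds the transition times. The resulting lower bound on $\partial_tu_A$ allows small errors to be absorbed by a change of time, as in \cite{fm}, \cite[Section~4.1]{dhz} and \cite{zz}. Bounds of this kind for ignition reactions are due to Zlato\v s \cite{z1}.

The main new step is Proposition~\ref{promain}. It says that the arrival times hardly change if, at regular intervals, the solution is replaced by $\psi_A$, where $A$ is the invaded set. The discarded leading edge does grow exponentially. However, it becomes significant only at places which the restarted solution has already invaded. The restarted evolution is a monotone growth process of finite range, to which we apply the martingale method of Armstrong and Cardaliaguet \cite{ac}, also used in \cite{zz}.

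\medskip\noindent{\bf Outline of the paper.} In Section~\ref{sec2} we estimate the transition times and deduce Theorems~\ref{thmono} and~\ref{thbist} from Theorem~\ref{thcrit}. Section~\ref{sec3} compares \eqref{eq} with the growth process. Theorem~\ref{thcrit} is proved in Section~\ref{sec4}. The Appendix (Section~\ref{sec5}) contains the proofs of a three-dimensional lemma and of Proposition~\ref{proslow}.

\section{Transition times}\label{sec2}

After collecting some elementary facts, we verify \eqref{W} in the settings of Theorems~\ref{thbist} and~\ref{thmono}. The letters $C,c$ denote positive deterministic constants which may change from line to line. They never depend on the set $A$ or on the scales $N$ and $L$ introduced below. For $z\in\Z^d$ we put $Q_z=z+[-\frac12,\frac12)^d$, and we write $[x]=z$ if $x\in Q_z$. Finally,
$$g(x)=\max\big(\partial_uf(x,0,\omega),0\big).$$

\subsection{Basic properties of the arrival times}

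By comparison, $u_A(t,\cdot)\ge\psi_A$, so that $u_A$ is nondecreasing in $t$. It is Lipschitz in $x$, uniformly in $(t,A,\omega)$. If $T_A\le t$ on a set $B$, then $u_A(t,\cdot)\ge\psi_B$ and hence $T_A\le t+T_B$. Together with $f\ge f_0$, this gives
\begin{equation}\label{tri}
T_A(x)\le T_A(z)+T_z(x),\qquad T_z(x)\le C(1+|x-z|).
\end{equation}
The solution of $u_t=\Delta u+f_0(u)$ starting from $\psi$ is close to $1$ on linearly growing balls. As $f_0'(1)<0$, it converges to $1$ exponentially on $B_{r_0}$, whence
\begin{equation}\label{exp}
1-u_A(T_A(x)+s,y)\le Ce^{-cs}\quad\hbox{for }s\ge0,\ |y-x|\le r_0 .
\end{equation}

Next, let $u,\tilde u$ be solutions in $(0,\infty)\times B_R(x)$, with values in $[0,1]$, such that $u(0,\cdot)\le\tilde u(0,\cdot)$ in $B_R(x)$. Comparing $u-\tilde u$ with $\sum_{j,\pm}\exp\big((M+d)t-R\pm\sqrt d\,(y_j-x_j)\big)$, we get
\begin{equation}\label{fs}
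u(t,y)\le\tilde u(t,y)+2d\exp\big((M+d)t-R+\sqrt d\,|y-x|\big).
\end{equation}
The choice $\tilde u=0$ shows that $u_A(t,x)\ge\eta$ implies $\dist(x,A)\le C_\eta(1+t)$.

\begin{lem}\label{lemut}
For $\eta\in(0,1/2)$ there are $C_\eta,C'_\eta\ge1$ such that, with $S=S_{\eta/2}(R)+C_\eta$,
$$\partial_tu_A(t,x)\ge e^{-C'_\eta S}\quad\hbox{if }|x|\le R,\ t\ge S+1\hbox{ and }\eta\le u_A(t,x)\le1-\eta .$$
\end{lem}

\begin{proof}
If $u_A(t-S,x)\ge\eta/2$, then $T_A(x)\le t-C_\eta$, and \eqref{exp} gives $u_A(t,x)>1-\eta$ for $C_\eta$ large. Hence $u_A(t-S,x)<\eta/2$. Since $\partial_tu_A$ is bounded for times at least $1$, there is $t'\in[t-S,t-c\eta]$ with $\partial_tu_A(t',x)\ge\eta/(4S)$. The function $\partial_tu_A\ge0$ solves a linear equation whose coefficient is bounded by $M$. Repeated use of the Harnack inequality between $t'$ and $t$ gives the result.
\end{proof}

\subsection{The case of unstable intermediate steady states}

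The following lemma adapts the proof of semistability in \cite[Section~3.2]{dhz}.

\begin{lem}\label{lemunst}
If all intermediate steady states are unstable, then, for each $\eta$, $S_\eta(R)$ is bounded uniformly in $R$ and $\omega$.
\end{lem}

\begin{proof}
It suffices to show that, for every $\eta\in(0,1/2)$,
\begin{equation}\label{infut}
\inf\big\{\partial_tu_A(t,x):\ t\ge1,\ \eta\le u_A(t,x)\le1-\eta\big\}>0,
\end{equation}
where the infimum is also taken over $A$ and $\omega$. Indeed, $u_A(\cdot,x)$ then passes from any positive level to any level below $1$ in bounded time. The Harnack inequality for $1-u_A$ then gives $u_A\ge\theta_1$ on $B_{r_0}(x)$.

Suppose that \eqref{infut} fails. After translations, we have reactions $h_n\to h$ in $\mathcal H$, solutions $u_n$ starting from $\psi_{A_n}$, and times $t_n\ge1$, with $u_n(t_n,0)\in[\eta,1-\eta]$ and $\partial_tu_n(t_n,0)\to0$.

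\emph{Step 1: limits along slow times.} Let $B$ be a ball and let $s_n\ge1$ satisfy $u_n(s_n,0)\ge\eta/2$ and $\min_B\partial_tu_n(s_n,\cdot)\to0$. We claim that $s_n\to\infty$, and that a subsequence of $u_n(s_n,\cdot)$ converges locally uniformly to a steady state for $h$.

By parabolic estimates, a subsequence of $u_n(s_n+\cdot,\cdot)$ converges to a solution whose time derivative is nonnegative and vanishes somewhere at time $0$. By the strong maximum principle this solution is stationary up to time $0$. If $s_n$ were bounded along a subsequence, the uniformly Lipschitz functions $\psi_{A_n}$ would therefore converge to a steady state which is positive at $0$. The sets $A_n$ would meet a fixed ball, so this steady state would equal $\theta_1$ on an open set. This is impossible because $h(\cdot,\theta_1)\ge f_0(\theta_1)>0$.

\emph{Step 2: use of the instability.} By Step~1 we may assume that $u_n(t_n,\cdot)\to w$, an intermediate steady state. Choose a ball $B$ centered at $0$ in which $\Delta+\partial_uh(x,w)$ has principal eigenvalue $\lambda>0$, with eigenfunction $0\le\varphi\le1$. Fix $\sigma\in(0,\eta/2)$ such that, for large $n$,
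$$|\partial_uh_n(x,s)-\partial_uh(x,w(x))|\le\lambda/2\quad\hbox{if }x\in B,\ |s-w(x)|\le\sigma .$$
Let $s_n$ be the first time in $[1,t_n]$ at which $u_n\ge w-\sigma$ in $B$. By monotonicity in time, $|u_n-w|\le\sigma$ in $[s_n,t_n]\times B$ for large $n$. In this cylinder, $\varphi$ is a subsolution of the linear equation satisfied by $\partial_tu_n$. Hence
$$\partial_tu_n(t_n,0)\ge\varphi(0)\min_B\partial_tu_n(s_n,\cdot),$$
and Step~1 applies to $s_n$. In particular $s_n>1$ for large $n$, so that $\max_B(w-u_n(s_n,\cdot))=\sigma$. In the limit we find a steady state $\tilde w\le w$ with $\max_B(w-\tilde w)=\sigma$. The function $z=w-\tilde w$ is positive by the strong maximum principle, and $\Delta z+\partial_uh(x,w)z\le\lambda z/2$ in $B$. Integrating against $\varphi$ gives $\lambda\le\lambda/2$, a contradiction.
\end{proof}

\subsection{The monostable case}

In case (ii) of Theorem~\ref{thmono}, some reactions in $\mathcal H$ may have semistable intermediate steady states. We use instead the instability of $0$ in a typical part of the medium.

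\begin{lem}\label{lemmono}
In case (ii) of Theorem~\ref{thmono}, almost surely $S_\eta(R)=O((\log R)^2)$ for every $\eta$.
\end{lem}

\begin{proof}
Let $\lambda_r$ be the principal Dirichlet eigenvalue of $\Delta+g$ in $B_r$. Let $\varphi_r$ be the eigenfunction with maximum $1$, extended by $0$. For a fixed cut-off function $\zeta$, the ergodic theorem gives $\int g\,\zeta(x/r)^2\ge cr^d$ for large $r$, while the Dirichlet integral of $\zeta(x/r)$ is $O(r^{d-2})$. Thus
\begin{equation}\label{lampos}
\lambda_r>0\ \hbox{ for large }r,\ \hbox{ almost surely.}
\end{equation}
For such $r$, the functions $a\varphi_r$ are subsolutions for all small $a>0$. By the strong maximum principle they lie below every positive steady state. Hence the solution starting from $a\varphi_r$ increases to the smallest positive steady state $w$, which is therefore a stationary random field. Integrating $-\Delta w=f(x,w)$ over large cubes gives $\E\int_{Q_0}f(x,w)=0$. As $f$ is monostable, $w\equiv1$ almost surely.

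Using \eqref{fs}, we can now fix deterministic positive numbers $r,\lambda,a,t_0,\ell$ such that $f\ge(g-\lambda)u$ for $u\in[0,a]$ and the following event has positive probability: $\lambda_r\ge2\lambda$, and the solution in $B_\ell$ with zero boundary values and initial datum $a\varphi_r$ lies above $\psi$ at time $t_0$. This event depends only on the restriction of $f$ to $B_\ell$. By independence and the Borel--Cantelli lemma, for large $R$ each $x\in B_R$ is within distance $C\log R$ of some $z\in\Z^d$ at which the translated event occurs.

Suppose that $u_A(t,x)\ge\eta$. The Lipschitz bound on $u_A$ and comparison with the heat equation give $u_A(t+1,\cdot)\ge b:=e^{-C(\log R)^2}$ in $B_r(z)$. Let $\varphi$ be the normalized principal eigenfunction in $B_r(z)$. Then $be^{\lambda s}\varphi$ is a subsolution as long as $be^{\lambda s}\le a$. Hence $T_A(z)\le t+C(\log R)^2$, and \eqref{tri} concludes the proof.
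\end{proof}

The remaining three-dimensional case is handled by the method of \cite{z1}. We give the proof in the Appendix.

\begin{lem}\label{lem3d}
If $d=3$, $f$ is monostable and $g\equiv0$, then, for each $\eta$, $S_\eta(R)$ is bounded uniformly in $R$ and $\omega$.
\end{lem}

\begin{proof}[Proof of Theorems~\ref{thmono} and~\ref{thbist}, given Theorem~\ref{thcrit}]
Theorem~\ref{thbist} follows from Lemma~\ref{lemunst}, and case (ii) of Theorem~\ref{thmono} from Lemma~\ref{lemmono}. If $d=3$ and (ii) fails, we discard a null set and apply Lemma~\ref{lem3d}.

If $d\le2$, or in case (iii), there is no intermediate steady state, so that Lemma~\ref{lemunst} applies. Indeed, such a state satisfies $-\Delta w\ge f_1(w)>0$, which is impossible for a bounded function if $d\le2$. In case (iii), we have $\sup w<1$: otherwise the Harnack inequality puts $w$ above a translate of $\psi$, and $w\equiv1$. Thus $-\Delta w\ge cw^{d/(d-2)}$ in $\R^d$, and this inequality has no positive solution \cite[Theorem~8.4]{qs}.
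\end{proof}

\section{Approximation by a growth process of finite range}\label{sec3}

From now on we assume \eqref{W}. We define the growth process in Section~\ref{sec31}. In Sections~\ref{sec32} and~\ref{sec33} we show that, with overwhelming probability, the linearized equation does not spread faster than \eqref{eq}. The comparison of \eqref{eq} with the growth process is carried out in Section~\ref{sec34}.

\subsection{The growth process}\label{sec31}

Put $K=M+d+1$, and let $N$ be a real number larger than a suitable constant $N_0\ge\rho$. Solve \eqref{eq} in $B_{KN}(x)$ with zero boundary values and initial datum $\psi_A$, where $\psi_\emptyset=0$. Let $T^N_A(x)\in[0,\infty]$ be the first time at which this solution lies above $\psi(\cdot-x)$. This time is nonincreasing in $A$. It depends only on $A\cap B_{2KN}(x)$ and on the restriction of $f$ to $B_{KN}(x)$. By \eqref{fs}, the truncated solution differs from $u_A$ by at most $Ce^{-N}$ in $[0,N]\times B_{r_0}(x)$. In view of \eqref{exp}, there is a constant $S_0$ such that
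\begin{equation}\label{loc}
T_A(x)\le T^N_A(x),\qquad\hbox{and}\qquad T^N_A(x)\le T_A(x)+S_0\ \hbox{ if }T_A(x)\le N-S_0 .
\end{equation}
For $A\subset\Z^d$, define
$$\Phi(A)=\{x\in\Z^d:\ T_A^N(x)\le N\},\qquad n_A(x)=\min\{n\ge0:\ [x]\in\Phi^n(A)\},$$
and $\Theta^N_A(x)=Nn_A(x)$. The map $\Phi$ is monotone and $\Phi(\emptyset)=\emptyset$. By \eqref{tri} and \eqref{loc},
$$(A+B_{cN})\cap\Z^d\subset\Phi(A)\subset A+B_{2KN}.$$
By induction, $T_A\le nN$ on $\Phi^n(A)$. Consequently, for nonempty $A,B\subset\Z^d$ and $x,y\in\R^d$,
\begin{gather}
T_A(x)\le\Theta_A^N(x)+C,\label{Th1}\\
\dist([x],A)/(2K)\le\Theta^N_A(x)\le C\big(N+\dist(x,A)\big),\label{Th2}\\
|\Theta^N_A(x)-\Theta^N_B(y)|\le C\big(N+|x-y|+d_H(A,B)\big),\label{Th3}\\
\Theta_A^N(x)\le t\quad\Longrightarrow\quad\Theta^N_A(x)=\Theta^N_{A\cap B_{2Kt}([x])}(x),\label{Th4}
\end{gather}
where $d_H$ is the Hausdorff distance. Our aim is an approximate converse of \eqref{Th1}.

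\subsection{Spreading from a single source}\label{sec32}

Since the range of dependence is finite, each nonzero translation of $\Z^d$ acts ergodically on the law of $f$. By \eqref{tri} and Kingman's theorem, for $x\in\Z^d$ the ratio $T_0(jx)/j$ converges almost surely and in $L^1$ to a constant $\mu(x)$. The function $\mu$ extends to a positively homogeneous convex function on $\R^d$, and
$$c|x|\le\mu(x)\le C|x|,\qquad \E T_0(x)=\mu(x)+o(|x|)\ \hbox{ as }|x|\to\infty.$$

\begin{lem}\label{lemup}
For $\delta\in(0,1)$ there are $C,c>0$ such that, with probability at least $1-Ce^{-cN}$,
$$T_0(x)\le(1+\delta)\mu(x)+\delta N\quad\hbox{for all }x\in\R^d .$$
\end{lem}

\begin{proof}
By \eqref{tri} and a union bound, it suffices to prove that $\PP\big(T_0(x)>(1+\delta)\mu(x)\big)\le Ce^{-c|x|}$ for $x\in\Z^d$. Fix a large $\ell$, cut the segment $[0,x]$ into equal parts of length between $\ell$ and $2\ell$, and round the division points to lattice points $0=x_0,\dots,x_j=x$. With $\ell'=C\ell$, \eqref{tri} and \eqref{loc} give
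$$T_0(x)\le\sum_{i=1}^jT^{\ell'}_{x_{i-1}}(x_i),\qquad T^{\ell'}_{x_{i-1}}(x_i)\le T_{x_{i-1}}(x_i)+S_0\le\ell' .$$
If $\ell$ is large, the expectation of the sum is at most $(1+\delta/2)\mu(x)$. The sum splits into a bounded number of sums of independent bounded variables, and Hoeffding's inequality applies to each of them.
\end{proof}

\subsection{The linearized equation}\label{sec33}

Let $P_t=e^{t(\Delta+g)}$ and $v_z(t,\cdot)=P_t\one_{Q_z}$. The operators $P_t$ are self-adjoint in $L^2(\R^d)$, and their kernels lie between those of $e^{t\Delta}$ and $e^{Mt}e^{t\Delta}$. We write $\|\cdot\|$ for the operator norm in $L^2$.

\begin{lem}\label{lemlin}
For $\delta\in(0,1)$ there are $\beta,C,c>0$ such that, with probability at least $1-Ce^{-cN}$,
$$e^{\beta t}v_0(t,x)\le Ce^{-cN}\quad\hbox{whenever }t\ge0\hbox{ and }\mu(x)\ge(1+\delta)t+\delta N .$$
\end{lem}

The rate function in Step~1 below is classical, see \cite{sz}. Step~3 borrows the fractional moments and the finite-volume criterion of \cite{am,asfh}.

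\begin{proof}
If $g\equiv0$ almost surely, the claim follows from the Gaussian bound, since $t+N\le C|x|$ in the region considered. We may thus assume that $g=\partial_uf(\cdot,0)\ge0$ and $\E\int_{Q_0}g>0$. Then \eqref{lampos} holds, by the same proof.

\emph{Step 1: the rate function.} For integers $n\ge1$ and $x,y\in\Z^d$, let $k_n(y,x)=\inf_{Q_x}v_y(n,\cdot)$. Then $k_{n+m}(y,x)\ge k_n(y,z)k_m(z,x)$ and
$$-C\big(n+|x-y|^2/n\big)\le\log k_n(y,x)\le Cn-c|x-y|^2/n .$$
By Kingman's theorem, for $\xi\in\mathbb Q^d$ the limit
$$I(\xi)=-\lim_{n\to\infty,\ n\xi\in\Z^d}\ n^{-1}\log k_n(0,n\xi)$$
exists almost surely and in $L^1$, and it is deterministic. For $\xi=0$, this last point holds because $k_{n+2}(z,z)\ge k_1(z,0)k_n(0,0)k_1(0,z)$ makes the limit translation invariant. Taking expectations, we see that $I$ is convex. Being locally bounded, it extends to a convex function on $\R^d$ with $I(\xi)\ge c|\xi|^2-C$. Its Legendre transform $I^*$ is finite.

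Comparison with principal eigenfunctions gives $\lambda_r\le-I(0)$ for every $r$. Since $\sup_r\lambda_r$ is the top of the spectrum of $\Delta+g$, we obtain
\begin{equation}\label{spec}
I(0)<0\qquad\hbox{and}\qquad\|P_t\|\le e^{-I(0)t}\ \hbox{ almost surely}.
\end{equation}

\emph{Step 2: if $\mu(\xi)>1$, then $I(\xi)>0$.} By convexity, continuity and $I(0)<0$, it is enough to prove that $\mu(\xi)\le1$ for every rational $\xi\neq0$ with $I(\xi)<0$. Put $\gamma=-I(\xi)/2$, and choose $\eta>0$ such that $f\ge(g-\gamma)u$ for $u\in[0,\eta]$. Fix $n$ such that $x=n\xi\in\Z^d$ and the stationary ergodic sequence
$$X_j=\log k_n(jx,(j+1)x)-\gamma n$$
has positive mean. Let $a_*=\eta e^{-Mn}$ and $a_j=\min\big(a_*,\inf_{Q_{jx}}u_0(jn,\cdot)\big)>0$. For $0\le t\le n$, the function $a_je^{-\gamma t}v_{jx}(t,\cdot)$ stays below $\eta$ and is therefore a subsolution of \eqref{eq}. Hence $a_{j+1}\ge\min(a_*,a_je^{X_j})$. Since $\sum_jX_j=+\infty$, we have $a_j=a_*$ for infinitely many $j$. For these $j$, \eqref{W} gives $T_0(jx)\le jn+o(j)$. Thus $\mu(x)\le n$.

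\emph{Step 3: a fractional moment bound.} Let $p\in\R^d$ and $\lambda>I^*(p)$. We claim that there are $s>0$ and a random variable $Z\ge0$ with $\E Z^s\le4$ such that
\begin{equation}\label{frac}
v_0(t,x)\le C(1+Z)e^{\lambda t-p\cdot x}\quad\hbox{for all }t\ge0,\ x\in\R^d .
\end{equation}
Let $m,\ell\ge2$ be integers and $n=m\ell$. For $y\in\Z^d$, let $\chi_y$ be the multiplication by the indicator function of the dilated cube $\ell Q_y$. Set
$$\Pi=e^{-\lambda n}P_n,\qquad b(y,y')=2e^{\ell p\cdot(y'-y)}\|\chi_{y'}\Pi\chi_y\| .$$
We choose successively $m$, two radii $R$ and $R'$, an exponent $\kappa$, and finally $\ell$.

If $\phi$ is supported in $\ell Q_y$ and $\|\phi\|_{L^2}\le1$, the Gaussian bounds give $|P_1\phi|\le e^{C\ell}v_{\ell y}(\ell,\cdot)$. Writing $P_n=P_1P_{n-2}P_1$, we deduce that
$$\|\chi_{y'}P_n\chi_y\|\le e^{C\ell}\int_{Q_{\ell y'}}v_{\ell y}(n+2\ell-2,\cdot)\le e^{C_0\ell}\,k_{(m+2)\ell}(\ell y,\ell y'),$$
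where $C_0$ depends only on $d$ and $M$. As $-I(\xi)\le I^*(p)-p\cdot\xi$, Step~1 yields, for every $y'$ and almost surely,
\begin{equation}\label{bsmall}
\limsup_{\ell\to\infty}\ \ell^{-1}\log b(0,y')\le C_0+(m+2)I^*(p)-m\lambda\le-2,
\end{equation}
provided $m$ is fixed large enough. By the Gaussian upper bound there are $C_1$ and $R$, independent of $\ell$, such that $b(y,y')\le e^{C_1\ell}$ always, and $b(y,y')\le e^{-\ell|y'-y|}$ if $|y'-y|>R$.

Define $\tilde b(y,y')\le b(y,y')$ as $b(y,y')$, with $P_n$ replaced by the Dirichlet semigroup in $B_{R'\ell}(\ell y)$. By the Feynman--Kac formula and the Schur test, this replacement changes $P_n\chi_y$ by at most $C\exp(Mn-cR'^2\ell^2/n)$ in norm. We fix $R'$, independently of $\ell$, such that $b\le\tilde b+e^{-\ell}/2$ for $|y'-y|\le R$. Call $y$ \emph{bad} if $\tilde b(y,y')>e^{-\ell}/2$ for some such $y'$. By \eqref{bsmall}, the probability $\pi_\ell$ of this event tends to $0$ as $\ell\to\infty$. Moreover, $\Z^d$ splits into $J$ classes, with $J$ independent of $\ell$, within each of which these events are independent.

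Let $q(z)=e^{-\kappa}$ for $|z|\le R$ and $q(z)=e^{-\kappa|z|}$ for $|z|>R$, and fix $\kappa$ so that $\sum_{z\in\Z^d}q(z)\le1/4$. With $s=\kappa/\ell$, we have
$$b(y,y')^s\le q(y'-y)\exp\big((C_1+1)\kappa\one_{\{y\ \rm bad\}}\big).$$
Now fix $\ell$ so large that $s\le1$, $\pi_\ell e^{J(C_1+1)\kappa}\le1$ and $\|\Pi\|\le1/2$. The last condition can be met by \eqref{spec}, because $\lambda>I^*(p)\ge-I(0)$. For distinct sites $y_0,\dots,y_j$, H\"older's inequality over the $J$ classes gives
\begin{equation}\label{saw}
\E\prod_{i=1}^jb(y_{i-1},y_i)^s\le2^j\prod_{i=1}^jq(y_i-y_{i-1}).
\end{equation}

Let $G=\sum_{k\ge0}\Pi^k$, so that $\|G\|\le2$. Inserting $\sum_y\chi_y$ between the factors, we write $\chi_yG\chi_0$ as a sum, over lattice paths from $0$ to $y$, of operators with nonnegative kernels. Cut each path after its last visit to $y_0=0$, then after its last visit to the following site $y_1$, and so on. The sites $y_i$ are distinct, and the loops at $y_i$ contribute a kernel which is at most that of $\chi_{y_i}G\chi_{y_i}$. Therefore
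$$Z:=\sup_{y\in\Z^d}e^{\ell p\cdot y}\|\chi_yG\chi_0\|\le2\sum_{j\ge0}\ \sum_{\substack{y_0=0,\,y_1,\dots,y_j\\ \rm distinct}}\ \prod_{i=1}^jb(y_{i-1},y_i).$$
Since $s\le1$, \eqref{saw} gives $\E Z^s\le4$.

For $t\le1$, \eqref{frac} follows from the Gaussian bound. For $t\ge1$ and $x\in\ell Q_y$, choose an integer $k$ with $t+1\le kn\le t+1+n$. By the Harnack inequality,
$$v_0(t,x)\le C\|\chi_yP_{kn}\one_{Q_0}\|_{L^2}\le Ce^{\lambda t}\|\chi_yG\chi_0\|,$$
which proves \eqref{frac}.

\emph{Step 4: conclusion.} Consider the closed cone $\Sigma=\{(t,x):\ t\ge0,\ \mu(x)\ge(1+\delta)t\}$. At each nonzero point of $\Sigma$, there is $p$ with $p\cdot x-tI^*(p)>0$. This is clear if $t=0$. If $t>0$, the supremum over $p$ equals $tI(x/t)$, which is positive by Step~2. By compactness there are $\beta>0$ and finitely many pairs $(p_i,\lambda_i)$, with $\lambda_i>I^*(p_i)$, such that
$$\max_i\,(p_i\cdot x-\lambda_it)\ge\beta(t+|x|)\quad\hbox{on }\Sigma .$$
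Then \eqref{frac} gives $e^{\beta t}v_0(t,x)\le C(1+\max_iZ_i)e^{-\beta|x|}$ on $\Sigma$. In the region of the lemma we have $|x|\ge c\delta N$, and Markov's inequality for the variables $Z_i$ completes the proof.
\end{proof}

\subsection{Discarding the leading edge}\label{sec34}

\begin{pro}\label{promain}
Almost surely, the following holds for every $R\ge1$, $\eta>0$ and $\delta\in(0,1/28)$, for all large integers $L$, with $N=\sqrt L$. Let $A\subset\Z^d$ be nonempty, and let $u$ be a solution of \eqref{eq} whose initial datum vanishes outside $A+B_{r_0}$. If $|x|\le RL$, $0\le t\le RL$ and $u(t,x)\ge3\eta$, then
$$\Theta^N_A(x)\le\frac t{1-14\delta}+N .$$
\end{pro}

\begin{proof}
It is enough to treat rational $\delta$ and small $\eta$. Let $\beta$ be given by Lemma~\ref{lemlin}. We assume that $\eta\le\min(\delta_0,1/4)$ and that $\partial_uf\le g+\beta$ for $u\in[0,2\eta]$.

\emph{Step 1: preparations.} By Lemmas~\ref{lemup} and~\ref{lemlin}, stationarity, \eqref{tri} and the Borel--Cantelli lemma, we have for all large $L$
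\begin{equation}\label{G1}
T_z(x)\le(1+\delta)\mu(x-z)+\delta N\quad\hbox{for }z\in B_{L^2},\ x\in\R^d,
\end{equation}
and
\begin{equation}\label{G2}
e^{\beta t}v_z(t,x)\le Ce^{-cN}\quad\hbox{if }z\in\Z^d\cap B_{L^2}\hbox{ and }\mu(x-z)\ge(1+\delta)t+\delta N .
\end{equation}
By \eqref{W}, $S_{\eta/2}(L^2)=o(N)$. Lemma~\ref{lemut} thus provides numbers $\eta_L\in(0,\eta]$, with $\eta_L=e^{-o(N)}$, such that for every nonempty set $B$
\begin{equation}\label{G3}
\delta\,\partial_tu_B(t,x)\ge M\eta_L\quad\hbox{if }|x|\le L^2,\ t\ge\delta N,\ \eta\le u_B(t,x)\le1-\eta .
\end{equation}

Replace $u(0,\cdot)$ by $u(0,\cdot)\one_{B_{L^{3/2}}}$, and $A$ by $A\cap B_{2L^{3/2}}$. This can only increase $\Theta_A^N$. By \eqref{fs}, it changes $u$ by less than $\eta$ in $[0,RL]\times B_{RL}$. So it suffices to prove the conclusion for the modified data, with $2\eta$ instead of $3\eta$. If the modified set is empty, then $u\equiv0$ and there is nothing to prove.

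Put $N'=(1-14\delta)N$, $t_n=nN'$ and $A_n=\Phi^n(A)$. We call $(s,z)\in[0,\infty)\times\Z^d$ a \emph{source} if $u(s,\cdot)\ge2\eta$ somewhere in $Q_z$, or if $s=0$ and $u(0,\cdot)\not\equiv0$ in $Q_z$. Define
$$\mathcal C_n=\big\{x\in\R^d:\ \mu(x-z)\le(1+\delta)(t_n-s)\hbox{ for some source }(s,z)\hbox{ with }s\le t_n\big\}.$$
We only consider indices with $t_{n}\le2RL$. By \eqref{fs} and \eqref{Th2}, the sets $\mathcal C_n$, and the sets where $u_{A_n}(t,\cdot)\ge\eta$ for some $t\le2N$, are then contained in $B_{L^2}$. We shall prove by induction that
\begin{equation}\label{ind}
T_{A_n}\le\delta N\ \hbox{ on }\mathcal C_n,\qquad\hbox{and, if }n\ge1,\quad[x]\in A_n\ \hbox{ for all }x\in\mathcal C_n .
\end{equation}
This implies the proposition. Indeed, if $u(t,x)\ge2\eta$, then $[x]\in\mathcal C_n$ for $n=\lfloor t/N'\rfloor+1$.

For $n=0$, \eqref{ind} follows from \eqref{tri}. Assume that it holds for some $n$.

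\emph{Step 2: the leading edge is negligible outside the invaded region.} For $0\le t\le N'$, set
$$w(t,\cdot)=e^{\beta t}P_t\,u(t_n,\cdot),\qquad V(t,\cdot)=u_{A_n}\big((1+\delta)t+7\delta N,\cdot\big).$$
Suppose that there is a source $(s,z)$ such that
\begin{equation}\label{cone}
s\le t_n\quad\hbox{and}\quad\mu(x-z)\le(1+\delta)(t_n+t-s)+\delta N .
\end{equation}
Since $\mu$ is additive along segments, some $y\in[z,x]$ belongs to $\mathcal C_n$ and satisfies $\mu(x-y)\le(1+\delta)t+\delta N$. By \eqref{tri}, \eqref{ind} and \eqref{G1},
\begin{equation}\label{old}
T_{A_n}(x)\le\delta N+(1+\delta)\big((1+\delta)t+\delta N\big)+\delta N\le t+6\delta N .
\end{equation}
Then \eqref{exp} gives $V(t,x)\ge1-Ce^{-c\delta N}\ge1-\eta_L$.

On the other hand, $f(x,u)\le(g+\beta)u+M\one_{\{u\ge2\eta\}}$. Duhamel's formula gives, with $t'=t_n+t$,
$$w(t,x)\le\sum_{(0,z)\ \rm source}e^{\beta t'}v_z(t',x)+M\int_0^{t_n}\sum_{(s,z)\ \rm source}e^{\beta(t'-s)}v_z(t'-s,x)\,ds .$$
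If no source satisfies \eqref{cone}, then \eqref{G2} yields $w(t,x)\le CL^{2d+1}e^{-cN}<\eta_L$. We have shown that
\begin{equation}\label{key}
w(t,x)\ge\eta_L\quad\Longrightarrow\quad V(t,x)\ge1-\eta_L .
\end{equation}

\emph{Step 3: a supersolution.} We claim that
\begin{equation}\label{super}
u(t_n+t,\cdot)\le V(t,\cdot)+w(t,\cdot)\quad\hbox{for }0\le t\le N' .
\end{equation}
This holds at $t=0$. As $u\le1$, it suffices to check that $V+w$ is a supersolution of \eqref{eq} on the set where $V+w<1$. On this set, $w<\eta_L$ by \eqref{key}, and the inequality to be checked reads
$$f(x,V+w)-f(x,V)\le\delta\,\partial_tu_{A_n}\big((1+\delta)t+7\delta N,x\big)+(g+\beta)w .$$
Both terms on the right are nonnegative. If $V<\eta$, the left-hand side is at most $(g+\beta)w$. If $\eta\le V\le1-\eta$, it is at most $M\eta_L$, and \eqref{G3} applies. If $V>1-\eta$, it is nonpositive by \eqref{H1}. This proves \eqref{super}.

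\emph{Step 4: end of the induction.} Let $x\in\mathcal C_{n+1}$, with associated source $(s,z)$. If $s\le t_n$, then \eqref{cone} holds with $t=N'$, and \eqref{old} gives $T_{A_n}(x)\le N'+6\delta N$.

Otherwise $s=t_n+t$ with $0<t\le N'$. By \eqref{key} and \eqref{super}, $V(t,\cdot)\ge\eta$ somewhere in $Q_z$. Hence
$$T_{A_n}(z)\le(1+\delta)t+7\delta N+S_\eta(L^2)+C\le t+9\delta N,$$
and \eqref{G1} gives
$$T_{A_n}(x)\le t+9\delta N+(1+\delta)^2(N'-t)+\delta N\le N'+13\delta N .$$
In both cases $T_{A_n}([x])\le N-\delta N+C\le N-S_0$, so that $[x]\in A_{n+1}$ by \eqref{loc}. Then $T_{A_{n+1}}(x)\le C\le\delta N$, and \eqref{ind} holds for $n+1$.
\end{proof}

\section{The effective motion}\label{sec4}

Here we prove Theorem~\ref{thcrit}. We estimate the fluctuations of $\Theta^N_A$ uniformly in $N$, construct $c^*$ from half-spaces, and then treat general initial sets.

\subsection{Fluctuations}

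The following lemma is a discrete version of the martingale estimate of \cite{ac}.

\begin{lem}\label{lemconc}
If $A\subset\Z^d$ is nonempty and deterministic, $r\ge N$ and $\dist(x,A)\le r$, then, for every $\lambda>0$,
$$\PP\big(|\Theta_A^N(x)-\E\Theta^N_A(x)|\ge\lambda\big)\le2\exp\Big(-\frac{\lambda^2}{CNr}\Big).$$
\end{lem}

\begin{proof}
By \eqref{Th2}, $n_A(x)\le Cr/N$, and by \eqref{Th4} we may assume that $A$ is finite. Let $A_k=\Phi^k(A)$, and let $\mathcal F_k$ be the finite $\sigma$-algebra generated by $A_0,\dots,A_k$. We have
$$n_A(x)=\min(k,n_A(x))+n_{A_k}(x),$$
and the first term on the right is $\mathcal F_k$-measurable.

An atom $\{A_0=a_0,\dots,A_k=a_k\}$ is determined by the restriction of $f$ to $a_k+B_{3KN}$. Let $a^+=(a_k+B_{5KN})\cap\Z^d$. Since occupied sites remain occupied, $n_{a^+}(x)$ is determined by the restriction of $f$ to the complement of $a_k+B_{4KN}$. It is thus independent of the atom. By \eqref{Th3}, $|n_{a^+}(x)-n_{a_k}(x)|\le C$. With $F(a)=\E\, n_a(x)$, it follows that
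$$\big|\E[n_A(x)\,|\,\mathcal F_k]-\min(k,n_A(x))-F(A_k)\big|\le C .$$
By \eqref{Th3} again, $|F(A_{k+1})-F(A_k)|\le C$. The martingale $\E[n_A(x)\,|\,\mathcal F_k]$ therefore has bounded increments, and it equals $n_A(x)$ for $k\ge Cr/N$. Azuma's inequality gives the result.
\end{proof}

\subsection{Half-spaces}

For $e\in\mathbb S^{d-1}$ and $s\in\R$, let $\Lambda_e^s=\{z\in\Z^d:\ z\cdot e\le s\}$. The parameter $L$ is always an integer.

\begin{lem}\label{lemhalf}
For every $e$ there is a number $\tau(e)\in[1/(2K),C]$ such that, for every $s\in\R$, almost surely and locally uniformly in $x$,
$$L^{-1}\Theta^{\sqrt L}_{\Lambda_e^{sL}}(Lx)\to\tau(e)(x\cdot e-s)^+\quad\hbox{as }L\to\infty .$$
\end{lem}

\begin{proof}
We omit the index $e$. Let $a_N(r)=\E\Theta^N_{\Lambda^0}(re)$ and $a(r)=\E T_{\Lambda^0}(re)$ for $r\ge0$. By stationarity and \eqref{Th3},
\begin{equation}\label{mean}
\big|\E\Theta^N_{\Lambda^s}(x)-a_N\big((x\cdot e-s)^+\big)\big|\le CN .
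\end{equation}

Let $r\ge N$, $0\le r'\le r$ and $x=(r+r')e$. By \eqref{Th2} and \eqref{Th4},
$$\Theta^N_{\Lambda^0}(x)\le\max_{y\in\Lambda^r\cap B_{Cr}(x)}\Theta^N_{\Lambda^0}(y)+\Theta^N_{\Lambda^r}(x).$$
For $y\in\Lambda^r$ we have $\Lambda^0\supset\Lambda^{y\cdot e-r}$, so that $\E\Theta^N_{\Lambda^0}(y)\le a_N(r)+CN$ by \eqref{mean}. Up to an error $CN$, the maximum may be restricted to $C(r/N)^d$ points. By Lemma~\ref{lemconc}, its expectation is at most $a_N(r)+C\sqrt{Nr\log(2r/N)}$. Hence
\begin{equation}\label{subadd}
a_N(r+r')\le a_N(r)+a_N(r')+CN^{1/3}r^{2/3}.
\end{equation}
Iterating with $r'=r$ gives $a_N(2^kr)/(2^kr)\le a_N(r)/r+C(N/r)^{1/3}$ for all $k\ge0$. Write a large number $R$ as a sum of distinct terms $2^kr$ plus a remainder smaller than $r$, and use \eqref{subadd} again. The errors add up to $o(R)$. Together with \eqref{Th1}, this yields
$$\limsup_{R\to\infty}\frac{a(R)}R\le\limsup_{R\to\infty}\frac{a_N(R)}R\le\frac{a_N(r)}r+C\Big(\frac Nr\Big)^{1/3}.$$
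Define $\tau(e)=\liminf_{L\to\infty}a_{\sqrt L}(L)/L$, which lies in $[1/(2K),C]$ by \eqref{Th2}. Taking $r=L$ and $N=\sqrt L$, we get $\limsup_{R\to\infty}a(R)/R\le\tau(e)$.

Conversely, apply Proposition~\ref{promain} to $u=u_{\Lambda^0}$, at the point $\sigma Le$ and at its arrival time. Together with \eqref{Th1} and dominated convergence, this gives
$$a_{\sqrt L}(\sigma L)=a(\sigma L)+o(L)\quad\hbox{for every }\sigma\ge0 .$$
The case $\sigma=1$ and \eqref{tri} show that $a(R)/R\to\tau(e)$. Therefore $a_{\sqrt L}(\sigma L)/L\to\sigma\tau(e)$ for every $\sigma\ge0$. For fixed $x$, the lemma now follows from \eqref{mean}, Lemma~\ref{lemconc} with $\lambda=L^{7/8}$, and the Borel--Cantelli lemma. Local uniformity is a consequence of \eqref{Th3}.
\end{proof}

\subsection{Proof of Theorem~\ref{thcrit}}

Put $c^*=1/\tau$. We pass from half-spaces to general sets by local comparison, in the spirit of \cite{bs,lz}.

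\begin{lem}\label{lemvisc}
The function $c^*$ is Lipschitz. Almost surely, the following holds for every nonempty open set $U$. If $L_k\to\infty$ and the sets $A_k\subset\Z^d$ satisfy $\dist(\cdot,A_k/L_k)\to\dist(\cdot,U)$ pointwise, then
$$W_k(x):=L_k^{-1}\Theta_{A_k}^{\sqrt{L_k}}(L_kx)\to\mathcal T_U(x)\quad\hbox{locally uniformly.}$$
\end{lem}

\begin{proof}
We work on the event where Lemma~\ref{lemhalf} holds for all $s\in\Z$ and all $e$ in a countable dense set $D\subset\mathbb S^{d-1}$. By \eqref{Th2} and \eqref{Th3}, any subsequence of $(W_k)$ has a further subsequence converging locally uniformly to a Lipschitz function $W\ge0$, whose zero set is $\overline U$.

Let $A,B\subset\Z^d$ be nonempty and $x\in\Z^d\setminus(A\cup B)$. The point $x$ belongs to $\Phi(\{n_A\le n_A(x)-1\})$ but not to $\Phi(\{n_B\le n_B(x)-2\})$. As $\Phi$ is monotone and has range $2KN$, there is $y\in\Z^d\cap B_{2KN}(x)$ with
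$$n_A(y)\le n_A(x)-1\qquad\hbox{and}\qquad n_B(y)\ge n_B(x)-1 .$$
We iterate this property $\lfloor h\sqrt{L_k}\rfloor$ times, for the set $A_k$ and a half-space $\Lambda_e^{sL_k}$, taken in either order. Let $x\notin\overline U$, $e\in D$ and $p=\tau(e)e$, and choose $s<x\cdot e$. For small $h>0$, we obtain in the limit two points $y_\pm\in B_{2Kh}(x)$ such that
\begin{align*}
W(y_+)&\ge W(x)-h,& p\cdot(y_+-x)&\le-h,\\
W(y_-)&\le W(x)-h,& p\cdot(y_--x)&\ge-h .
\end{align*}

Let $\phi$ be of class $C^1$, $q=\nabla\phi(x)$ and $\kappa\ge0$. If $W-\phi$ has a local maximum at $x$, then $(q-\kappa p)\cdot(y_+-x)\ge(\kappa-1)h-o(h)$. If it has a local minimum, then $(\kappa p-q)\cdot(y_--x)\ge(1-\kappa)h-o(h)$. Hence
\begin{equation}\label{touch}
\kappa-1\le2K|q-\kappa p|\ \hbox{ at a maximum},\qquad1-\kappa\le2K|q-\kappa p|\ \hbox{ at a minimum}.
\end{equation}
First take $A_k=\Lambda^0_{e'}$ with $e'\in D$, $q=\tau(e')e'$ and $\kappa=\tau(e')/\tau(e)$. Then \eqref{touch} gives $|c^*(e)-c^*(e')|\le2K|e-e'|$. This conclusion is deterministic and $D$ is arbitrary, so it holds for all $e,e'$.

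In the general case, take $\kappa=H(q)$ and, if $q\neq0$, let $e\to q/|q|$ within $D$. Then $\kappa p\to q$, and \eqref{touch} shows that $W$ is a viscosity solution of \eqref{eik}. Since $H$ is positively homogeneous, $V=1-e^{-W}$ is a bounded Lipschitz viscosity solution of $V+H(\nabla V)=1$ in $\R^d\setminus\overline U$, vanishing on $\overline U$. Such a solution is unique by the comparison theorem of Crandall and Lions \cite{cl}. Thus $W=\mathcal T_U$, and the whole sequence converges.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thcrit}]
Fix $\omega$ such that Proposition~\ref{promain} and Lemma~\ref{lemvisc} hold. Let $U$, $\theta'$ and $u^\eps$ be as in Definition~\ref{defhom}. Put $u(t,x)=u^\eps(\eps t,\eps x)$, $L=\lceil1/\eps\rceil$ and $N=\sqrt L$. By \eqref{H2} and \cite{aw}, there are $r,t_0>0$ such that the solution of $u_t=\Delta u+f_0(u)$ starting from $\theta'\one_{B_r}$ lies above $\psi$ at time $t_0$. Define
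$$A^-_\eps=\{z\in\Z^d:\ B_r(z)\subset U/\eps\},\qquad A^+_\eps=\{z\in\Z^d:\ Q_z\cap(U/\eps)\neq\emptyset\}.$$
Since $U$ is open, Lemma~\ref{lemvisc} applies to both families along any sequence $\eps\to0$. Therefore $\eps\,\Theta^N_{A_\eps^\pm}(x/\eps)\to\mathcal T_U(x)$ locally uniformly.

By comparison, $u(t_0+t,\cdot)\ge u_{A^-_\eps}(t,\cdot)$. Hence \eqref{Th1} and \eqref{exp} show that $u^\eps\to1$ locally uniformly in $\{t>\mathcal T_U(x)\}$. Next, $u(0,\cdot)$ vanishes outside $A_\eps^++B_{r_0}$. Given a compact subset of $\{0\le t<\mathcal T_U(x)\}$ and $\eta>0$, Proposition~\ref{promain} with $\delta$ small shows that $u^\eps<3\eta$ on this set for small $\eps$. Thus \eqref{eq} homogenizes.
\end{proof}

\section{Appendix}\label{sec5}

We first prove Lemma~\ref{lem3d}. The idea comes from \cite{z1}: a disturbance running far ahead of the invaded region would leave behind a chain of reacting points, and in $\R^3$ such a chain has infinite Newtonian potential.

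\begin{proof}[Proof of Lemma~\ref{lem3d}]
By \eqref{tri}, mollifying $T_A$ on a large fixed scale gives a smooth function $\hat T$ with
$$|\hat T-T_A|\le C,\qquad|\nabla\hat T|\le1/(4\nu),\qquad|\Delta\hat T|\le1/4,$$
where $\nu>0$ does not depend on $A$ or $\omega$. The function $E=e^{4\nu^2(t-\hat T(x))}$ satisfies $E_t-\Delta E\ge2\nu^2E$. It suffices to treat small $\eta$. Since $g\equiv0$, we may assume that $f\le\nu^2u$ for $u\in[0,\eta]$.

\emph{Step 1: an entire solution.} For $t_*>0$, let
$$S=\sup\{\hat T(x)-t:\ 0\le t\le t_*,\ u_A(t,x)\ge\eta\}.$$
By \eqref{tri} and \eqref{fs}, $u_A(t,x)\ge\eta$ implies $\hat T(x)\le C_\eta(1+t)$, so $S$ is finite. If the lemma fails, then $S\to\infty$ along some sequence of triples $(\omega,A,t_*)$.

For large $S$, the inequality $u_A\le e^{4\nu^2S}E$ holds at $t=0$, and also where $t\le t_*$ and $u_A\ge\eta$. By the maximum principle it holds for all $t\le t_*$. Choose $(t_0,x_0)$ with $t_0\le t_*$, $u_A(t_0,x_0)\ge\eta$ and $\hat T(x_0)-t_0\ge S-1$. Then $t_0\to\infty$. Move $(t_0,x_0)$ to the origin and pass to a limit. We obtain a reaction $h\in\mathcal H$ and an entire solution $u$ for $h$, nondecreasing in $t$, with
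$$u(0,0)\ge\eta,\qquad u(t,x)\le e^{4\nu^2(1+t)+\nu|x|}\ \hbox{ for }t\le0 .$$
The shifted arrival times tend to infinity at every point. Hence $\sup u<1$, by the Harnack inequality for $1-u$.

The limit $w=u(+\infty,\cdot)$ is a Lipschitz steady state with $\sup w<1$, and
$$\int_{\R^3}\frac{f_1(w(x))}{4\pi|x|}\,dx\le w(0).$$
Let $\mathcal J$ be the set of integers $j\ge0$ such that $w\ge\eta$ somewhere in $\{j\le|x|\le j+1\}$. Then $\sum_{j\in\mathcal J}(1+j)^{-1}<\infty$, so $\mathcal J$ has density zero.

\emph{Step 2: this solution moves too slowly.} Let $\chi(x)=\exp\sqrt{9+\nu^2|x|^2}$, which satisfies $\Delta\chi\le2\nu^2\chi$. Define $r(t)$ by $e^{-\nu r(t)}=\sup_xu(t,x)/\chi(x)$. Then $r$ is nonnegative and nonincreasing, $r(0)<\infty$, and $r(-n)\ge4\nu(n-1)$. By comparison,
\begin{equation}\label{env}
u(t+s,\cdot)\le e^{(M+2\nu^2)s-\nu r(t)}\chi\quad\hbox{for }s\ge0,
\end{equation}
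so that $r(t)-r(t+1)\le C$.

Now let $Z(s,\cdot)=e^{3\nu^2s-\nu r(t)}\chi$ for $0\le s\le1$. Suppose that $u(t+s,x)>\max(Z(s,x),\eta)$ at some point. Then $w(x)\ge\eta$, and \eqref{env} together with $u\le1$ gives $\big||x|-r(t)\big|\le C$. If there is no such point, the maximum principle gives $u(t+s,\cdot)\le Z(s,\cdot)$, hence $r(t)-r(t+1)\le3\nu$. Thus each interval $[r(t+1),r(t)]$ either has length at most $3\nu$ or lies in a fixed neighborhood of $\mathcal J$. Summing over $t=-n,\dots,-1$, we get
$$r(-n)-r(0)\le3\nu n+o(r(-n)),$$
which contradicts $r(-n)\ge4\nu(n-1)$.
\end{proof}

Proposition~\ref{proslow} reduces to a Liouville theorem for homogeneous equations. Theorems of this type, in every dimension, are due to Liu, Wang, Wei and Wu \cite{lwww}. We include a proof of the case we need.

\begin{proof}[Proof of Proposition~\ref{proslow}]
By compactness there are $\gamma>0$ and $\delta\in(0,1/2)$ such that $k'\le-\gamma$ on $[0,\delta]\cup[1-\delta,1]$ for all $k\in\mathcal K$. By the maximum principle, every intermediate steady state takes some value in $[\delta,1-\delta]$. If the proposition fails, we translate, let $\kappa\to0$ and pass to a limit. We obtain $k\in\mathcal K$ and a solution $0<w<1$ of $\Delta w+k(w)=0$ in $\R^d$, with $w(0)\in[\delta,1-\delta]$ and
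$$\int k'(w)\zeta^2\le\int|\nabla\zeta|^2\quad\hbox{for all }\zeta\in H^1(\R^d).$$

Put $q=|\nabla w|$, $\mathcal D=q^2|D^2w|^2-|D^2w\,\nabla w|^2\ge0$ and $E=\{\delta\le w\le1-\delta\}$. Testing with $q\zeta$ gives the Sternberg--Zumbrun inequality \cite{stz}
$$\int_{\{q>0\}}q^{-2}\mathcal D\,\zeta^2\le\int q^2|\nabla\zeta|^2 .$$

We claim that there are $R,c>0$ such that $\int_{B_R(x)}\mathcal D\ge c$ for all $x\in E$. Otherwise, translates of $w$ converge in $C^2_{loc}$ to a semistable solution $0<\tilde w<1$ for which $\mathcal D\equiv0$. Where the gradient does not vanish, $\mathcal D=q^4|\nabla(\nabla\tilde w/q)|^2$, so its direction is locally constant. By unique continuation for the directional derivatives, $\tilde w$ depends on one variable only. As $\int_0^1k>0$, it is the constant $\vartheta_k$, a nonconstant periodic function, or a ground state. All of these are unstable, as shown in \cite[Section~2.4]{dhz}. This proves the claim.

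Take $\zeta=\exp(-\sigma\sqrt{1+|x|^2})$ with $\sigma>0$ small. We have
$$\Delta q^2\ge-2k'(w)q^2\ge2\gamma q^2-C\one_E\qquad\hbox{and}\qquad\Delta\zeta^2\le4\sigma^2\zeta^2.$$
Integrating by parts, and then using the claim and the boundedness of $q$, we obtain
$$\int q^2\zeta^2\le C\int_E\zeta^2\le C\int\mathcal D\,\zeta^2\le C\sigma^2\int q^2\zeta^2,$$
with constants independent of $\sigma$. Hence $q\equiv0$. Thus $w\equiv\vartheta_k$, which is unstable, a contradiction.
\end{proof}

\end{document}
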